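\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\P{\mathbb{P}}
\def\cI{\mathcal{I}}
\def\cT{\mathcal{T}}
\def\cK{\mathcal{K}}
\def\cH{\mathcal{H}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\eps{\varepsilon}
\def\sgn{\operatorname{sgn}}

\begin{document}

\title[The multicoloured Szemer\'edi theorem]{Lower bounds for the multicoloured Szemer\'edi theorem: quasipolynomial bounds fail for progressions of length 5}
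\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k \geq 5$. We construct multicoloured sets without $k$-term arithmetic progressions in $\{1,\dots,N\}$ of size $N\exp(-(\log\log N)^{O_k(1)})$. The previous lower bound, from Rankin's construction of 1961, had the shape $N\exp(-(\log N)^{c_k})$. It follows that the recent quasipolynomial bounds for Szemer\'edi's theorem are false in the multicoloured setting, and that the removal lemma for progressions of length $5$ in the integers has no quasipolynomial bound. For progressions of length $4$ we lower the exponent of $\log N$ in the multicoloured problem from Behrend's $1/2$ to $1/3$.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{progression} of length $k$ we mean a tuple $(x+td)_{0 \leq t < k}$, with $d=0$ permitted. Let $r_k(N)$ be the greatest size of a set in $[N] = \{1,\dots,N\}$ all of whose progressions of length $k$ are constant. Szemer\'edi \cite{szemeredi} proved that $r_k(N) = o_k(N)$, and the general shape of this function now appears to be settled:
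\begin{enumerate}
\item Behrend \cite{behrend} and Rankin \cite{rankin} gave constructions showing that $r_k(N) \geq N\exp(-O_k((\log N)^{1/\lceil \log_2 k\rceil}))$;
\item Green and Tao saved a power of $\log N$ for progressions of length $4$, first in $\F_p^n$ \cite{gt-ia} and later in the integers \cite{gt-iii};
\item Kelley and Meka \cite{kelley-meka} obtained the quasipolynomial bound $r_3(N) \ll N\exp(-(\log N)^{c})$, and a 2026 preprint of OpenAI \cite{openai} gives $r_k(N) \ll_k N\exp(-(\log N)^{c_k})$ for every $k$.
\end{enumerate}

Szemer\'edi's theorem has a well-known strengthening in which the $k$ terms are drawn from $k$ different sets. A family of progressions $x^{(1)},\dots,x^{(M)}$ is called a \emph{multicoloured progression-free set} of size $M$ if
\[ \big(x^{(j_0)}_0, x^{(j_1)}_1,\dots,x^{(j_{k-1})}_{k-1}\big) \hbox{ is a progression only when } j_0 = j_1 = \dots = j_{k-1}. \]
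Write $m_k(N)$ for the largest such $M$ with all terms in $[N]$. Families of constant progressions show that $m_k(N) \geq r_k(N)$. Much less is known about this problem:
\begin{enumerate}
\item The arithmetic removal lemma, due to Green \cite{green-reg} for one equation and to Shapira \cite{shapira} and Kr\'al', Serra and Vena \cite{ksv} for systems, implies that $m_k(N) = o_k(N)$. The known proofs involve tower functions or worse, even for $k=3$ \cite{fox}.
\item In $\F_p^n$ with $k=3$, the exponential bound of Ellenberg and Gijswijt \cite{eg} extends to the multicoloured problem \cite{bccgnsu}, and the removal lemma has polynomial bounds \cite{fox-lovasz}.
\item In the integers, the only lower bounds for $m_k(N)$ that we know of in the literature are those inherited from $r_k(N)$.
\end{enumerate}

In view of (2) one might hope that the quasipolynomial bounds for $r_k(N)$ also hold for $m_k(N)$. Our main result is that they do not.

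\begin{theorem}\label{main}
For each $k \geq 5$ there is a constant $C_k$ such that
\[ m_k(N) \geq N\exp\big(-(\log\log N)^{C_k}\big) \]
for all sufficiently large $N$.
\end{theorem}

Together with \cite{openai}, this shows that the ordinary and multicoloured problems have quite different answers. The loss $\log(N/r_k(N))$ is at least a power of $\log N$, whereas $\log(N/m_k(N))$ is at most a power of $\log\log N$. The proof of Theorem \ref{main} is elementary and uses none of the results quoted above.

The removal lemma for progressions states that for every $\eps>0$ there is a $\delta>0$ with the following property. If $A_0 \times \dots \times A_{k-1} \subseteq [N]^k$ contains at most $\delta N^2$ progressions, then all of them can be destroyed by deleting at most $\eps N$ elements from the sets $A_t$. Rankin's construction shows that $\log(1/\delta)$ must be at least a certain power of $\log(1/\eps)$. We can replace this power by an exponential.

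\begin{corollary}\label{main-cor}
Let $k \geq 5$. For small $\eps$, any $\delta$ for which the removal lemma holds for all large $N$ satisfies
\[ \delta \leq \exp\big(-\exp((\log (1/\eps))^{c_k})\big), \]
where $c_k>0$ depends only on $k$.
\end{corollary}

\begin{proof}
Let $N_0$ be the largest integer with $\exp(-(\log\log N_0)^{C_k}) \geq 5\eps$. By Theorem \ref{main} there is a multicoloured progression-free set in $[N_0]$ of size $M \geq 5\eps N_0$. Its $t$-th terms are distinct for each $t$, so $M \leq N_0$. It remains progression-free modulo $2N_0$, because second differences of elements of $[N_0]$ are smaller than $2N_0$ in magnitude.

For $N \geq 2N_0$, let $A_t$ consist of the elements of $[N]$ congruent modulo $2N_0$ to one of the $t$-th terms. Then $\prod_t A_t$ contains at most $M(N/N_0)^2 \leq N^2/N_0$ progressions. Translating the original progressions by multiples of $2N_0$ gives at least $MN/4N_0 > \eps N$ progressions, no two of which agree in any position. Hence $\delta < 1/N_0$.
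\end{proof}

The construction needs five terms. For four terms a much simpler argument, given in Appendix \ref{four-sec}, still improves on Behrend's exponent.

\begin{theorem}\label{four}
We have $m_4(N) \geq N\exp(-O((\log N)^{1/3}))$.
\end{theorem}

We do not know whether $m_3(N)$ and $m_4(N)$ obey quasipolynomial upper bounds. We obtain no new bound for $r_k(N)$ itself, or for its analogue in $\F_p^n$.

\section{Notation and an outline of the argument}\label{outline-sec}

Behrend's construction, in the form given by Green and Wolf \cite{green-wolf}, maps $[N]$ at random to a torus $\T^D$, where $\T = \R/\Z$. One restricts to the box $(0,\frac12)^D$, in which progressions cannot wrap around, and then to a thin spherical shell. The box costs a factor $2^{-D}$ and the shell a factor $N^{-O(1/D)}$, so the best choice is $D \approx \sqrt{\log N}$. We will show that for multicoloured progressions of length $5$, wrap-around can be prevented at a cost of only $\exp(-(\log D)^{O(1)})$. We may then take $D$ almost as large as $\log N$.

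The main step is Proposition \ref{doubling}. It says that a coordinate which has already been unwrapped can be used to unwrap another at almost no cost, and is still available afterwards. Thus $O(\log D)$ rounds deal with all $D$ coordinates.

To see why this might be possible, recall that any three terms of a progression satisfy a linear equation. Wrap-around in this equation is ruled out if the three terms lie in suitable \emph{windows} of measure $\frac58$. Suppose that each of five positions is given its own window, and that a random choice of three positions is required to lie in theirs. Each position is called upon with probability $\frac35$, which is less than $\frac58$. If the choice is hidden from the individual positions, the remaining cases can therefore be used to cover the complement of each window, and no density is lost. The windows carry penalties of rapidly decreasing sizes, arranged so that those of the two idle positions are always negligible beside those of the three active ones. The hidden choice is stored in the common difference of the coordinate that was unwrapped earlier.

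In \S\ref{reduction-sec} we set up a language for combining such steps. In \S\ref{thin-sec} we show how to store hidden information, and \S\ref{window-sec} contains the argument with windows. We return to the integers in \S\ref{integer-sec}.

Several ingredients are borrowed. Our reductions are a quantitative form of the combinatorial degenerations of algebraic complexity theory \cite{bcs}, which were applied to corners in \cite{cftz}; weight functions on tori play a similar role in \cite{ehps}. The final sampling and pruning is of the kind used in \cite{green-wolf,kss}. In \S\ref{thin-sec} we use additive secret sharing and the usual gate-by-gate encoding of a circuit. The decreasing penalties, with a small loss at one end, are analogous to spatial coupling in coding theory \cite{kru}.

\emph{Notation.} Except in Lemma \ref{sampling} and the appendix, $k \geq 5$ is fixed. Implied constants may depend on $k$. The letter $t$ denotes a \emph{position}, that is, an element of $\{0,\dots,k-1\}$. From now on $\eps>0$ is sufficiently small in terms of $k$, and $\ell := \log(1/\eps)$. We write $\{x\}$ for the fractional part and $x \bmod q$ for the least nonnegative residue. The notation $|\cdot|$ denotes the measure of a subset of a probability space, the cardinality of a family, or the Euclidean norm, according to context.

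\section{Reductions between systems of progressions}\label{reduction-sec}

\begin{definition}[Systems]
A \emph{system} is a probability space together with a set of $k$-tuples of its points, called \emph{edges}. A \emph{finite system} is a system on a finite set with the uniform measure. We write $\cT$ for the system of progressions in $\T$, and $\cI$ for the system of real progressions in $(0,1)$. An edge of a product of systems is a tuple which is an edge in every factor.
\end{definition}

All our systems are products of finite systems and copies of $\cI$ and $\cT$. We write their points as $(\sigma,y)$, with $\sigma$ the discrete part and $y$ the vector of continuous coordinates.

\begin{definition}[Reductions]\label{reduction-def}
Let $\cX$ and $\cY$ be systems with the same number of continuous coordinates. A \emph{reduction} $\cX \to \cY$ of \emph{complexity} $R \geq 1$ and \emph{loss} $\eps$ consists of the following data.

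For each $t$ there is a finite family of disjoint subsets of $\cX$, called $t$-\emph{cells}, and a measurable function $u_t$ from their union to $[-R,R]$. Each cell $C$ is the image of an injection $\phi_C : \cY \to \cX$ of the form
\[ \phi_C(\sigma,y) = \big(\sigma'(C,\sigma),\, a(C,\sigma) + \rho y\big), \]
where $\rho$ is a diagonal matrix with entries in $[1/R,1]$, the same for all cells. Finally, there is a family $F$ of tuples $(C_0,\dots,C_{k-1})$, with $C_t$ a $t$-cell. We require that:
\begin{enumerate}
\item if $x$ is an edge of $\cX$ and each $x_t$ lies in a $t$-cell, then $\sum_t u_t(x_t)$ is either $0$ or at least $1$;
\item the edges for which this sum is $0$ are exactly the tuples $(\phi_{C_t}(z_t))_t$ with $(C_t)_t \in F$ and $z$ an edge of $\cY$;
\item there is a random element $(C_t)_t$ of $F$ such that $\P(C_t = C) \leq \exp(\eps)|C|$ for every $t$ and every $t$-cell $C$.
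\end{enumerate}
\end{definition}

For example, the single cell $(0,\frac12)$ with $u_t = 0$ gives a reduction $\cT \to \cI$ of complexity $2$ and loss $\log 2$. Every system reduces to itself with complexity $1$ and no loss.

\begin{lemma}\label{compose}
The product of two reductions, of complexities $R$ and $R'$, is a reduction of complexity $R+R'$. Their composition, when defined, is a reduction of complexity $(k+2)RR'$. In both cases the losses add.
\end{lemma}

\begin{proof}
For a product, take products of cells and add the functions. For a composition, take the cells $\phi_C(C')$, which have measure $|C||C'|$, and on them the functions $(kR'+1)u_t + u'_t \circ \phi_C^{-1}$. If $\sum_t u_t \geq 1$ on an edge, then the new sum is at least $1$. Otherwise the edge comes from an edge of the intermediate system, and the new sum equals $\sum_t u'_t$ on that edge. In both cases the new family is indexed by $F \times F'$, and we choose the two random elements independently.
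\end{proof}

We can now state the main step, which will be proved in the next two sections.

\begin{proposition}[Doubling]\label{doubling}
There is a reduction $\cI \times \cT \to \cI^2$ of complexity $\exp(\ell^{O(1)})$ and loss $\eps$.
\end{proposition}

\begin{corollary}\label{unwrap}
For large $D$ there is a reduction $\cT^D \to \cI^D$ of complexity $\exp((\log D)^{O(1)})$ and loss $2$.
\end{corollary}

\begin{proof}
Reduce the first factor to $\cI$ with loss $\log 2$. Then, in each of $\lceil \log_2 D\rceil$ rounds, pair off as many copies of $\cI$ with copies of $\cT$ as possible, and apply Proposition \ref{doubling} with $\eps = 1/D$ to each pair. There are $D-1$ applications in all, and Lemma \ref{compose} gives the stated bounds.
\end{proof}

Call a function on edges \emph{separable} if it can be written as $\sum_t u_t(x_t)$. We shall use two sources of such functions. First, for a sequence $f = (f_t)$ and $0 \leq j \leq 4$, let $[f]_j$ be the coefficient of $t^j$ in the polynomial of degree at most $4$ which takes the values $f_0,\dots,f_4$ at $0,\dots,4$. This is a fixed linear combination of the $f_t$. If $z^1,\dots,z^j$ are real progressions with differences $d_1,\dots,d_j$, then
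\begin{equation}\label{top}
d_1 \cdots d_j = [z^1 \cdots z^j]_j.
\end{equation}
Thus every polynomial of degree at most $4$ in the differences is separable.

Secondly, put
\[ \Delta f := \frac{(k-2)f_0 - (k-1)f_1 + f_{k-1}}{(k-1)(k-2)}, \qquad g(z) := z^2 + \{z\}(1-\{z\}). \]
The operator $\Delta$ annihilates affine sequences and sends $(t^2)_t$ to $1$. The function $g$ is convex, and equals $(2p+1)z - p(p+1)$ on $[p,p+1]$ for each integer $p$.

\begin{lemma}\label{kink}
Let $\mu>0$, and let $z$ be a real progression with $\{z_t\} \in (\mu,1-\mu)$ for all $t$. If the $z_t$ all have the same integer part then $\Delta g(z) = 0$. Otherwise $\Delta g(z) \geq 2\mu/k^2$.
\end{lemma}

\begin{proof}
Between $z_0$ and $z_{k-1}$, the function $g(z)$ differs by an affine function from $\sum_n |z-n|$, the sum being over the integers between these two points. From each $|z-n|$ subtract the affine function which agrees with it near $z_1$. What remains is nonnegative, vanishes at $z_1$, and is at least $2\mu$ at one of $z_0$ and $z_{k-1}$.
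\end{proof}

\section{Thin progressions and hidden information}\label{thin-sec}

Let $\cK_L$ be the finite system of progressions in $\{0,\dots,L-1\}$ with difference $0$ or $1$. An edge of $\cK_L$ carries one bit, its difference, about which a single term says almost nothing when $L$ is large. Our first lemma splits off a copy of $\cK_L$ from $\cI$, using a quartic with two wells.

\begin{lemma}\label{emit}
For $L \geq k$ there is a reduction $\cI \to \cK_L \times \cI$ of complexity $(L/\eps)^{O(1)}$ and loss $O(\eps)$.
\end{lemma}

\begin{proof}
Let $B := \lceil C_0L/\eps\rceil$, where $C_0$ is a large constant, and rescale $(0,1)$ to $(0,LB)$. For $0 \leq c < B$, the $c$-th cell consists of the points
\[ x = B\sigma + c + y, \qquad \sigma \in \{0,\dots,L-1\}, \quad y \in (\eps,1-\eps). \]
It is a copy of $\cK_L \times \cI$ of measure $(1-2\eps)/B$. Let $F$ consist of the constant tuples of cells. Its uniform distribution gives loss $O(\eps)$.

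For a progression $x_t = B\sigma_t + c_t + y_t$ with difference $d$, define
\[ \Psi := \frac{d^2(d-B)^2}{B^2} + \Delta\big(y(1-y)\big) - \Big(\frac{4[\sigma y^3]_4 - 2[y^3]_3}{B} + \frac{[y^4]_4}{B^2}\Big). \]
This is separable by \eqref{top}, and the last bracket is always $O(L/B)$. Write $d = Be+\delta$, with $e \in \{0,1\}$ chosen to minimise $|\delta|$. The first term of $\Psi$ is
\begin{equation}\label{wells}
\delta^2\Big(1 + \frac{(2e-1)\delta}{B}\Big)^2 = \delta^2 + \frac{(4e-2)\delta^3}{B} + \frac{\delta^4}{B^2},
\end{equation}
which is at least $\delta^2/4$. The second term is at least $-1/12$. Hence $\Psi \geq 1/8$ if $|\delta| \geq 1$.

Suppose that $|\delta|<1$, and put $z_t := x_0+t\delta = x_t - Bet$. Then $\{z_t\} = y_t$, and so $\Psi = \Delta g(z) + O(L/B)$. If the integer parts of the $z_t$ are not all equal, Lemma \ref{kink} gives $\Psi \geq \eps/k^2$. If they are all equal, then
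\[ c_t = c_0, \qquad \sigma_t = \sigma_0 + te, \qquad y_t = y_0+t\delta. \]
In this case the last bracket in $\Psi$ cancels the last two terms of \eqref{wells}, and $\Psi = \Delta g(z) = 0$. Conversely, every edge of $\cK_L \times \cI$ placed in a single cell falls under this last case. The function $k^2\Psi/\eps$ therefore has the required properties.
\end{proof}

Next we show that a power of $\cK_L$ can stand in for any finite system whose edges are easy to recognise. Say that a finite system $\cH$ on $\{0,\dots,H-1\}$ is \emph{checkable in size} $s$ if there is a Boolean circuit, with at most $s$ inputs and gates, having the following property: a tuple $(w_t)_t$ is an edge if and only if the circuit accepts the binary expansions of the $w_t$ together with some auxiliary string. We refer to the points of $\cH$ as \emph{labels}. The difficulty is to deliver to each position its own label without telling it anything about the others.

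\begin{lemma}\label{simulate}
Suppose that $\cH$ is checkable in size $s$, and that there is a reduction $\cH \times \cT \to \cI$ of complexity $R$ and loss $O(\eps)$. Then for some $r \leq (s+\ell)^{O(1)}$ and $L = \lceil r/\eps\rceil$ there is a reduction $\cK_L^r \times \cT \to \cI$ of complexity $RL^{O(1)}$ and loss $O(\eps)$.
\end{lemma}

\begin{proof}
By Bertrand's postulate there is an odd prime $q_1$ with $(k-1)/2 < q_1 \leq k-1$. No difference of distinct positions is divisible by both $2$ and $q_1$. Put $a := \lceil \log_2(H/\eps)\rceil$.

\emph{Reading the labels.} For $q \in \{2,q_1\}$, a \emph{$q$-block} is a group of $q-1$ copies of $\cK_L$. The \emph{digit} of a point of the block is the sum of its coordinates modulo $q$. To each position $t$ we assign $a$ blocks with $q=2$ and $a$ blocks with $q=q_1$. Given a point $\sigma$, read the digits in these blocks as the expansions of integers $U \in [0,2^a)$ and $V \in [0,q_1^a)$, and define
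\[ w_t(\sigma) := (U+V) \bmod H. \]

\emph{Checking the labels.} We add further copies of $\cK_L$, called \emph{registers}, whose differences serve as Boolean variables. Let $z$ be the progression in one copy of $\cK_L$ in a $q$-block, and let $b := z_0 \bmod q$. Introduce $q-1$ registers with differences $e_1,\dots,e_{q-1}$, and form the penalty
\[ (b - e_1 - \dots - e_{q-1})^2. \]
This is separable. Indeed, we also have $b = z_q \bmod q$, so if $z'$ is a register with difference $e$ then
\[ be = \frac1q\big((z_q \bmod q)z'_q - (z_0 \bmod q)z'_0\big). \]
The term $b^2$ depends only on position $0$, and the remaining terms are covered by \eqref{top}.

When all these penalties vanish on an edge $(\sigma_t)_t$, the labels $w_t(\sigma_t)$ can be computed from the differences alone, since $z_t \equiv b + t(z_1-z_0) \pmod q$. Thus there is a circuit of $(s+\ell)^{O(1)}$ NAND gates which takes these differences and an auxiliary string, and checks that the labels form an edge of $\cH$. Introduce a register for each auxiliary bit and each gate. For a gate with inputs $e,e'$ and output $e''$ add the penalty $(e''-1+ee')^2$, and for the output $e$ of the circuit add $1-e$. These are separable by \eqref{top}.

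Let $r$ be the total number of copies of $\cK_L$, which does not depend on $L$, and let $P$ be the sum of the penalties. Then $P$ is a nonnegative integer, and it is separable into functions of size $L^{O(1)}$. If $P=0$, the labels form an edge of $\cH$. Conversely, if the labels form an edge, the differences in the registers can be chosen to make $P=0$.

The cells of the given reduction have the form $\{w\} \times J$, with $J$ an arc. As new $t$-cells we take the sets $\{\sigma\} \times J$ for which $\{w_t(\sigma)\} \times J$ is a $t$-cell. The separable function
\[ (kR+1)P + \sum_t u_t(w_t(\sigma_t),x_t) \]
satisfies (1) and (2) of Definition \ref{reduction-def}. The new family consists of the tuples with $P=0$ lying above members of the old family.

\emph{The random element.} Start with the random tuple $(\{w_t\} \times J_t)_t$ of the given reduction, and condition on it. Independently for each $t$, choose $(U,V)$ uniformly subject to $U+V \equiv w_t \pmod H$. Since $H/2^a \leq \eps$, the probabilities of individual values of $U$, of $V$ and of $(U,V)$ are at most $\exp(O(\eps))$ times
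\begin{equation}\label{shares}
2^{-a}, \qquad q_1^{-a} \qquad \hbox{and} \qquad H(2q_1)^{-a}
\end{equation}
respectively. Each $q$-block assigned to $t$ now has a prescribed digit $v$. Independently in each such block, choose the differences so that their sum is uniform on $\{0,\dots,q-1\}$. Then choose the $t$-th terms uniformly from $[k,L-k)^{q-1}$, subject to having digit $v$.

Consider the point of this block in position $t'$. If $q \mid t'-t$, it has digit $v$, and takes each value with probability at most $\exp(O(1/L))\,qL^{1-q}$. If $q \nmid t'-t$, its digit is shifted by a uniform residue, and it takes each value with probability at most $\exp(O(1/L))L^{1-q}$, whatever $v$ may be.

If $t' \neq t$, the first case occurs for at most one of the two primes. By \eqref{shares}, the point in position $t'$ of all the blocks assigned to $t$ then has density at most $\exp(O(\eps))$ with respect to the uniform measure. If $t'=t$, the density is at most $\exp(O(\eps))H$, and the point has label $w_t$.

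Finally, choose the differences in the registers so that $P=0$, and their initial terms independently and uniformly in $[0,L-k)$. Removing the conditioning, we obtain
\[ \P(\sigma_t = \sigma,\ J_t = J) \leq \exp(O(\eps))\, HL^{-r}\, \P(w_t = w_t(\sigma),\ J_t = J) \leq \exp(O(\eps))\, L^{-r}|J|, \]
which is condition (3).
\end{proof}

\section{Unwrapping the circle}\label{window-sec}

We now construct the finite system to which Lemma \ref{simulate} will be applied.

\begin{proposition}\label{windows}
There is a finite system $\cH$, checkable in size $\ell^{O(1)}$, and a reduction $\cH \times \cT \to \cI$ of complexity $\exp(O(\ell^2))$ and loss $O(\eps)$.
\end{proposition}

Fix the parameters
\[ \mu := 1/\lceil 1/\eps\rceil, \quad T := \lceil 10\ell\rceil, \quad Q := 12^T/\mu, \quad G := 12^{T+1}Q, \quad \Lambda := 100Q^4. \]
For $x \in \T$ and $1 \leq n \leq T+1$, put
\[ X_n(x) := 12^nQx \in \R/Q\Z, \qquad Y(x) := \{12^{T+1}x\}. \]
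A \emph{basic arc} is an arc $(j+(\mu,1-\mu))/G$ with $j \in \Z/G\Z$ and $\mu Q \leq j \bmod Q < (1-\mu)Q$. The basic arcs have total measure $(1-2\mu)^2$. On each of them, $Y$ and $\{QY\} = \{Gx\}$ lie in $(\mu,1-\mu)$, the integer parts of $QY$ and of the $X_n$ are constant, and each $X_n$ is at distance at least $1/Q$ from the integers.

We use five triples $S$ of positions. Each comes with coefficients $(c_t)_{t \in S}$ such that $\sum_{t\in S} c_tx_t = 0$ for every progression $x$:
\[
\begin{array}{c|ccccc}
S & \{0,1,2\} & \{1,2,3\} & \{2,3,4\} & \{0,3,4\} & \{0,1,4\} \\ \hline
(c_t) & (1,-2,1) & (1,-2,1) & (1,-2,1) & (1,-4,3) & (3,-4,1)
\end{array}
\]
Every coefficient divides $12$, every triple contains two consecutive positions, and every $t \leq 4$ lies in exactly three triples. For $t \leq 4$ and $1 \leq c \leq 4$, let $\chi_t(c)$ be the proportion of these three in which $|c_t| = c$.

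\begin{definition}[Windows]
Let $1 \leq n \leq T$, $1 \leq c \leq 4$ and $b \in \Z/Q\Z$. The \emph{window} $(n,c,b)$ is the set of $x \in \T$ for which the \emph{local coordinate}
\[ \xi := (X_n(x)-b) \bmod (Q/c) \]
is less than $5Q/(8c)$.
\end{definition}

Let $(\pi_n)_{1 \leq n \leq T}$ be the probability distribution proportional to $(10/9)^n$. A \emph{type} is either a pair $(n,c)$ as above or the symbol ``blank''. In a position $t \leq 4$, give the type $(n,c)$ the weight $\frac{24}{25}\pi_n\chi_t(c)$, and give blank the weight $\frac25\pi_T$. The total weight is
\begin{equation}\label{total}
\frac{24}{25} + \frac{1}{25(1-(9/10)^T)} \leq 1+\eps.
\end{equation}
In a position $t \geq 5$ the only type is blank, with weight $1$. For each $t$, partition $\{0,\dots,Q-1\}$ into intervals indexed by the types, each of length at least $Q/(1+2\eps)$ times the corresponding weight. This is possible by \eqref{total}, since there are $O(T)$ types and $\eps Q \geq 12^T$.

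A \emph{label} is a quadruple of integers $(\iota,b,\lambda,h)$ with
\[ 0 \leq \iota < Q, \qquad 0 \leq b < Q, \qquad |\lambda| \leq Q^2+Q, \qquad 0 \leq h < Q\Lambda^T. \]
Its type in position $t$ is given by the interval containing $\iota$. A label of type $(n,c)$ has the window $(n,c,b)$.

\begin{definition}[The system $\cH$]\label{h-def}
A tuple of labels $w_t = (\iota_t,b_t,\lambda_t,h_t)$ is an edge of $\cH$ if there exist $1 \leq n \leq T$, a triple $S$, a residue $v \in \Z/Q\Z$, an integer $\tau$ with $|\tau| \leq Q^2$, and integers $0 \leq p_t < 5Q/(8|c_t|)$ for $t \in S$, such that the following hold.
\begin{itemize}
\item[(a)] For $t \in S$, the label $w_t$ has type $(n,|c_t|)$, and
\[ v-b_t \equiv p_t \pmod{Q/|c_t|}, \qquad \lambda_t = p_t + \sgn(c_t)\tau. \]
\item[(b)] We have $\big|\sum_{t \in S} c_t\big(p_t - \frac{5Q}{16|c_t|}\big)\big| \leq 8$.
\item[(c)] For $t \notin S$, either $w_t$ is blank, or it has a type $(n+1,c)$ and
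\[ \frac{5Q}{8c} + 60 \leq (12v-b_t) \bmod (Q/c) \leq \frac{Q}{c}-60. \]
\item[(d)] We have $h_0-h_1 = \Lambda^{T-n}\kappa + 30Q^3\Lambda^{T-n-1}m$, where $m \leq 2$ is the number of non-blank labels outside $S$ and
\[ \kappa := -\sum_{t \in S}|c_t|p_t(p_t+1) - 2\tau\sum_{t \in S}c_tp_t. \]
\end{itemize}
\end{definition}

These conditions involve arithmetic on integers with $O(\ell^2)$ binary digits, and tables with $O(\ell)$ entries. So if we number the labels in mixed radix, $\cH$ is checkable in size $\ell^{O(1)}$.

For a label $w$ of type $(n,c)$ in position $t$, define
\[ f_t(w,x) := \Lambda^{T-n} \times \begin{cases} c\,\big(g(\xi) - (2\lambda+1)\xi\big) & \hbox{if $x$ lies in the window of $w$,} \\ 30Q^3 & \hbox{otherwise.} \end{cases} \]
The expression in the first case has magnitude at most $4Q^3$. For a blank label put $f_t(w,x) := 0$. On the edges of $\cH \times \cT$ we then have the separable function
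\[ \Phi := \sum_t f_t(w_t,x_t) - h_0 + h_1. \]

\begin{lemma}\label{pin}
Let $w$ be an edge of $\cH$, with data as in Definition \ref{h-def}, and let $x$ be a progression in $\T$ whose terms lie in basic arcs. Say that $x$ is \emph{pinned} if, for each $t \in S$, the local coordinate $\xi_t$ of $x_t$ has integer part $p_t$.
\begin{enumerate}
\item If $x$ is not pinned, then $\Phi \geq 1/Q$.
\item If $x$ is pinned, then $\Phi = 0$ and $(Y(x_t))_t$ is a real progression.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Sigma := \Lambda^{n-T}\sum_{t \in S}f_t(w_t,x_t) - \kappa$. Suppose first that $x_t$ lies in its window for all $t \in S$. By (a),
\[ \sum_{t \in S}c_t(\xi_t-p_t) \equiv \sum_{t \in S}c_t(X_n(x_t)-v) \equiv 0 \pmod Q. \]
Each $\xi_t$ is within $5Q/(16|c_t|)$ of $5Q/(16|c_t|)$. By (b), the left-hand side therefore has magnitude at most $\frac{15}{16}Q+8 < Q$, and so it vanishes. Substituting for $\lambda_t$ from (a), we find that the terms in $\tau$ cancel and
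\[ \Sigma = \sum_{t \in S}|c_t|\big(g(\xi_t) - (2p_t+1)\xi_t + p_t(p_t+1)\big). \]
Each bracket vanishes if $\xi_t \in [p_t,p_t+1]$, and is otherwise at least twice the distance from $\xi_t$ to this interval. Thus $\Sigma = 0$ if $x$ is pinned, and $\Sigma \geq 2/Q$ if not.

Suppose instead that some $x_t$ with $t \in S$ lies outside its window, so that $x$ is not pinned. We have $|\kappa| \leq 12Q^3$, as $\kappa = \sum_{t \in S}|c_t|(g(p_t)-(2\lambda_t+1)p_t)$. Hence $\Sigma \geq (30-8-12)Q^3$.

It follows from (d) that whenever $x$ is not pinned,
\[ \Phi \geq \Lambda^{T-n}\Big(\frac2Q - \frac{68Q^3}{\Lambda}\Big) \geq \frac1Q. \]
This proves (1).

Now let $x$ be pinned. For $t \in S$ we have $X_n(x_t) \equiv v+\{\xi_t\} \pmod{Q/|c_t|}$. Multiply by $12$, and use the two consecutive positions in $S$. This gives
\begin{equation}\label{lift}
X_{n+1}(x_t) \equiv 12(v+y_t) \pmod Q \qquad \hbox{for all } t,
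\end{equation}
where $y$ is the real progression agreeing with $\{\xi_t\}$ in those two positions. For $t \leq 4$ we have $|y_t|<5$. By (c), each non-blank position outside $S$ therefore has $x_t$ outside its window, and (d) gives $\Phi = 0$.

It also follows from \eqref{lift} that the progression $(12^{T+1}x_t)_t$ in $\T$ has a difference of magnitude less than $12^T/Q = \mu$. Since each $Y(x_t)$ lies in $(\mu,1-\mu)$, these numbers form a real progression.
\end{proof}

The next lemma says that pinning can be arranged with almost no bias in any one position.

\begin{lemma}\label{hide}
For each basic arc $J$ there is a random edge $w$ of $\cH$ such that the constant progressions in $J$ are pinned, and such that each $w_t$ has density at most $\exp(O(\eps))$ with respect to the uniform measure on labels.
\end{lemma}

\begin{proof}
Choose $n$ with distribution $\pi$, and choose $S$ and $\tau$ uniformly, all independently. Let $v$ be the integer part of $X_n$ on $J$.

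Let $(U_t)_{t \in S}$ be three random variables, each uniform on $[-\frac12,\frac12]$, whose sum is zero. A standard example is $V-\frac12$, $\{V+\frac12\}-\frac12$ and $\frac12-\{2V\}$, with $V$ uniform on $[0,1]$. For $t \in S$ set
\[ p_t := \Big\lfloor \frac{5Q}{8|c_t|}\Big(\frac12+\sgn(c_t)U_t\Big)\Big\rfloor. \]
Then $p_t$ is uniform on its range, and (b) holds because $\sum_{t \in S}|c_t| \leq 8$. Define $\lambda_t$ by (a), and choose $b_t$ uniformly among the solutions of the congruence in (a). Given $n$ and $S$, the residue $b_t$ is then uniform among the $5Q/8$ values whose window contains $J$.

If $t \notin S$, $t \leq 4$ and $n<T$, give position $t$ the type $(n+1,c)$, where $c$ has distribution $\chi_t$. Choose $b_t$ uniformly among the $3Q/8-O(1)$ values satisfying (c), and choose $\lambda_t$ uniformly. The resulting window is disjoint from $J$. All other positions are blank, with $b_t$ and $\lambda_t$ uniform.

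In every position choose $\iota_t$ uniformly from the interval belonging to its type. Finally, choose $h_1$ uniformly from $[\Lambda^T,(Q-1)\Lambda^T)$, define $h_0$ by (d), and choose the other $h_t$ uniformly. The right-hand side in (d) has magnitude at most $\Lambda^T$, so $h_0$ lies in the permitted range. We have constructed an edge of $\cH$ for which the constant progressions in $J$ are pinned.

Fix $t \leq 4$ and a window $(n',c,b)$. If this window contains $J$, it can be given to position $t$ only when $t \in S$, and this happens with probability
\[ \pi_{n'}\cdot\frac35\cdot\chi_t(c)\cdot\frac{8}{5Q} = \frac{24}{25}\cdot\frac{\pi_{n'}\chi_t(c)}{Q}. \]
If it does not contain $J$, it can be given only when $t \notin S$. The probability is then $0$ if $n'=1$, and otherwise is at most
\[ \pi_{n'-1}\cdot\frac25\cdot\chi_t(c)\cdot\frac{8+O(1/Q)}{3Q} = (1+O(1/Q))\,\frac{24}{25}\cdot\frac{\pi_{n'}\chi_t(c)}{Q}. \]
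The position is blank with probability $\frac25\pi_T$. In view of the weights of the types, each value of $(\iota_t,b_t)$ has probability at most $\exp(O(\eps))Q^{-2}$. The same is clear for $t \geq 5$. Conditionally on $(\iota_t,b_t)$, the randomness of $\tau$ and $h_1$ ensures that $(\lambda_t,h_t)$ has density at most $1+O(1/Q)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{windows}]
The cells are the sets $\{w\} \times J$, with $w$ a label and $J$ a basic arc. We use the separable function
\[ \frac{k^2}{\mu}\Big(2Q^3\Phi + \Delta\big(g(QY(x_t))\big)_t\Big), \]
whose summands have size $\exp(O(\ell^2))$. The second term in the bracket always has magnitude at most $Q^2$. By Lemmas \ref{pin} and \ref{kink}, the function vanishes if $x$ is pinned and the integers $\lfloor QY(x_t)\rfloor$ are all equal, and it is at least $1$ otherwise.

Let $F$ be the family of tuples of cells which contain an edge on which the function vanishes. On such an edge the numbers $\{Gx_t\} = \{QY(x_t)\}$ form a real progression, so the edge is the image of an edge of $\cI$. It follows that the left endpoints of the arcs form a progression in $\T$, and hence that every edge of $\cI$ is mapped to a progression. The function vanishes on all of these, because the condition for vanishing depends only on the cells. This proves (1) and (2) of Definition \ref{reduction-def}.

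For (3), choose a basic arc $J$ uniformly, choose $w$ as in Lemma \ref{hide}, and take the tuple $(\{w_t\} \times J)_t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{doubling}]
Proposition \ref{windows} and Lemma \ref{simulate} give a reduction $\cK_L^r \times \cT \to \cI$, with $r \leq \ell^{O(1)}$ and $L = \lceil r/\eps\rceil$. Applying Lemma \ref{emit} $r$ times in succession, with $\eps/r$ in place of $\eps$, gives a reduction $\cI \to \cI \times \cK_L^r$. Both have complexity $\exp(\ell^{O(1)})$ and loss $O(\eps)$. By Lemma \ref{compose}, so does
\[ \cI \times \cT \to \cI \times \cK_L^r \times \cT \to \cI \times \cI. \]
It remains only to divide $\eps$ by a constant.
\end{proof}

\section{Returning to the integers}\label{integer-sec}

The following lemma holds for every $k \geq 3$. We measure sets of progressions $(x+td)_t$ in a torus by the Haar measure of the pairs $(x,d)$.

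\begin{lemma}\label{sampling}
Let $A_0,\dots,A_{k-1}$ be measurable subsets of a torus, and let $\Omega$ be the set of progressions in $\prod_t A_t$. Suppose that, for every $t$ and every point $x$, the differences of the members of $\Omega$ with $t$-th term $x$ form a set of measure at most $1/(4kN)$. Then $m_k(N) \gg |\Omega|N^2$.
\end{lemma}

\begin{proof}
Choose $\theta,\alpha,\beta$ independently and uniformly in the torus, and put
\[ B_t := \{n \in [N] : n\theta+\alpha+t\beta \in A_t\}. \]
A progression $(n+tm)_t$ in $[N]$ is sent to the progression with initial term $n\theta+\alpha$ and difference $m\theta+\beta$. This pair is uniformly distributed and independent of $\theta$. So $(n+tm)_t$ lies in $\prod_t B_t$ with probability $|\Omega|$.

Condition on this pair. At most $2kN$ other progressions in $[N]$ agree with the given one in some position. The image of each has a uniformly distributed difference, so each lies in $\prod_t B_t$ with probability at most $1/(4kN)$. With probability at least $\frac12$, none of them does.

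There are $\gg N^2$ progressions in $[N]$. So for some $\theta,\alpha,\beta$ there are $\gg |\Omega|N^2$ progressions in $\prod_t B_t$ which agree in no position with any other progression in $\prod_t B_t$. These form a multicoloured progression-free set.
\end{proof}

We can now prove Theorem \ref{main}. Let $C_1 \geq 1$ be such that Corollary \ref{unwrap} holds with complexity $R = \exp((\log D)^{C_1})$, and apply it with
\[ D := \big\lfloor \log N/(\log\log N)^{C_1+1}\big\rfloor. \]
The cells are translates of a single box, of volume $\nu \geq R^{-D}$. The centres of the cells in a member of $F$ form a progression, so such a member is determined by its first two cells. Hence $|F| \leq \nu^{-2}$.

We first make $F$ roughly regular. Put $I := \lceil\log_2|F|\rceil+1$ and $K := 20kI$, so that $K \ll \log N$. Starting from $F_0 := F$, obtain $F_{i+1}$ from $F_i$ by discarding, for each $t$, the $t$-cells that occur in more than $\frac12K\nu|F_i|$ members of $F_i$, together with all members containing them. Each step discards at most $2/(K\nu)$ cells in each position. The random element of $F$ meets one of these with probability at most $2k\exp(2)/K < 1/I$. Thus $F_I$ is not empty, and so $|F_{i+1}| \geq \frac12|F_i|$ for some $i<I$.

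Set $F' := F_{i+1}$, and call the cells not yet discarded at that point \emph{surviving}. Then $F'$ consists of all members of $F$ made up of surviving cells, and each surviving $t$-cell occurs in at most $K\nu|F'|$ of them. In particular $K\nu|F'| \geq 1$.

Next we choose the thickness of a spherical shell. Let $\omega(\eta)$ be the volume of a ball of radius $\eta$ in $\R^D$, and define $\eta$ by
\begin{equation}\label{eta}
3K\nu^2|F'|\,\omega(\eta) = \frac{1}{4kN}.
\end{equation}
Our bounds on $|F'|$ give $1/(12kKN) \leq \omega(\eta) \leq R^D/N$. Since $(\eta/\sqrt D)^D \leq \omega(\eta) \leq (2\eta)^D$, the choice of $D$ ensures that, for large $N$,
\begin{equation}\label{eta-size}
\exp\big(-2(\log\log N)^{C_1+1}\big) \leq \eta \leq \frac{1}{4kD}.
\end{equation}

Consider the progressions $x_t = \phi_{C_t}(y+te)$ with $(C_t)_t \in F'$, $y \in (k\eta,1-k\eta)^D$ and $|e| \leq \eta$. Call these \emph{good}. They form a set of measure at least $\frac12\nu^2|F'|\omega(\eta) \gg 1/(KN)$. Define the \emph{colour} of a point $x = \phi_C(y)$ of a surviving $t$-cell to be
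\[ \big(\lfloor 2k\,u_t(x)\rfloor,\ \lfloor D|y|^2/\eta^2\rfloor\big). \]
There are $(DR/\eta)^{O(1)}$ colours. By the pigeonhole principle we can choose a colour class $A_t$ in each position so that the good progressions in $\prod_t A_t$ have measure
\begin{equation}\label{good}
\gg \frac{1}{KN}\Big(\frac{\eta}{DR}\Big)^{O(1)} \geq \frac1N\exp\big(-(\log\log N)^{O(1)}\big).
\end{equation}

Let $x$ be any progression in $\prod_t A_t$, and compare it with a good one. The first component of the colour gives $\sum_t u_t(x_t) \leq \frac12$, so this sum vanishes. Therefore $x_t = \phi_{C_t}(y_t)$, where $(C_t)_t \in F'$ and $(y_t)_t$ is a real progression, with difference $e$ say. We have
\[ 2|e|^2 = |y_0|^2-2|y_1|^2+|y_2|^2, \]
so the second component of the colour gives $|e|^2 \leq (1+2/D)\eta^2$. Thus $e$ lies in a ball of volume at most $3\omega(\eta)$.

If $x_t$ is given, there are at most $K\nu|F'|$ choices for the tuple of cells. For each of these the difference of $x$ is confined to a set of measure $3\nu\omega(\eta)$. By \eqref{eta}, the hypothesis of Lemma \ref{sampling} holds. That lemma and \eqref{good} now give Theorem \ref{main}.

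\appendix

\section{Progressions of length 4}\label{four-sec}

Here we prove Theorem \ref{four}. As in Rankin's construction \cite{rankin}, we apply Behrend's argument a second time, to the values of a quadratic form. Along a progression of length $4$ these values satisfy $w_0-3w_1+3w_2-w_3 = 0$, and Behrend's argument does not apply to this equation. In the multicoloured problem, however, we may substitute $w_t = \lambda_ts_t$ with
\[ (\lambda_0,\lambda_1,\lambda_2,\lambda_3) := (-1,1,3,5). \]
This produces the convex equation
\begin{equation}\label{convex}
s_0+3s_1+5s_3 = 9s_2.
\end{equation}

Let $N$ be large, and put $D := \lceil 3(\log N)^{1/3}\rceil$ and $\eta := 2^{-D}$. For a parameter $2 \leq \Gamma \leq 2^{D/2}$, define $\theta \in \R^D$ by $\theta_j := \Gamma^{j-1}/D$, and put $\zeta := (\eta/\theta_D)^{1/2}$. Let $A_t^*$ be the set of $(x,y) \in \T^D \times \T^D$ such that $x \in (0,\frac12)^D$ and
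\[ y+|x|^2\theta \equiv \lambda_ts \pmod{\Z^D} \]
for some $s \in (0,\frac1{20})^D$, which is then unique. Give such a point the colour $\lfloor |s|^2/\eta^2\rfloor$. There are $\exp(O(D))$ colours.

Take a progression $(x_t,y_t)_t$ in $\prod_t A_t^*$. The $x_t$ form a real progression, with difference $d$ say, and so
\begin{equation}\label{second}
\lambda_ts_t - 2\lambda_{t+1}s_{t+1} + \lambda_{t+2}s_{t+2} \equiv 2|d|^2\theta \pmod{\Z^D} \qquad (t=0,1).
\end{equation}
Subtracting these gives \eqref{convex} modulo $\Z^D$, and hence in $\R^D$. Consequently
\begin{equation}\label{variance}
|s_0|^2+3|s_1|^2+5|s_3|^2-9|s_2|^2 = |s_0-s_2|^2+3|s_1-s_2|^2+5|s_3-s_2|^2.
\end{equation}

Call a progression \emph{good} if $x_0 \in [\frac18,\frac38]^D$, $|d| \leq \zeta$, $s_0 \in [\frac1{40},\frac1{30}]^D$ and $|s_1-s_0| \leq \eta$. These are conditions on its first two terms. Since $\zeta^2|\theta| \leq 2\eta$, the recurrence \eqref{second} shows that a good progression lies in $\prod_t A_t^*$ and has $|s_t-s_0| \ll \eta$ for all $t$. With $\omega$ as in \S\ref{integer-sec}, the good progressions have measure at least $\exp(-O(D))\omega(\zeta)\omega(\eta)$. We may choose colour classes $A_t \subseteq A_t^*$ so that a bound of the same form holds for the good progressions in $\prod_t A_t$.

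For any progression in $\prod_t A_t$, comparison with a good one in \eqref{variance} shows that the $s_t$ are within $O(\eta)$ of one another. By \eqref{second}, each number $2|d|^2\theta_j$ is then within $O(\eta)$ of an integer. The first is at most $1/18$, each is $\Gamma$ times its predecessor, and $\Gamma\eta = o(1)$. By induction on $j$, the integer is always $0$. Taking $j=D$ gives $|d| \ll \zeta$.

Given the $t$-th term and $d$, the difference of $(y_t)_t$ is determined by the value of $s$ in a neighbouring position, and so lies in a ball of radius $O(\eta)$. The differences of the progressions in $\prod_t A_t$ with a given $t$-th term therefore have measure at most
\[ \delta := C_2^D\,\omega(\zeta)\,\omega(\eta), \]
where $C_2$ is an absolute constant.

Finally, $\delta$ is continuous in $\Gamma$, and $\log(1/\delta) = \frac12D^2\log\Gamma+O(D^2)$. This is less than $\log N$ when $\Gamma=2$, and greater than $2\log N$ when $\Gamma = 2^{D/2}$. We may thus choose $\Gamma$ so that $\delta = 1/(16N)$. Lemma \ref{sampling} then gives $m_4(N) \gg \exp(-O(D))N$, which is Theorem \ref{four}.

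\begin{thebibliography}{99}

\bibitem{behrend} F.~A.~Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. U.S.A. \textbf{32} (1946), 331--332.

\bibitem{bccgnsu} J.~Blasiak, T.~Church, H.~Cohn, J.~A.~Grochow, E.~Naslund, W.~F.~Sawin and C.~Umans, \emph{On cap sets and the group-theoretic approach to matrix multiplication}, Discrete Anal. (2017), Paper No.~3.

\bibitem{bcs} P.~B\"urgisser, M.~Clausen and M.~A.~Shokrollahi, \emph{Algebraic complexity theory}, Springer, 1997.

\bibitem{cftz} M.~Christandl, O.~Fawzi, H.~Ta and J.~Zuiddam, \emph{Larger corner-free sets from combinatorial degenerations}, arXiv:2111.08262.

\bibitem{eg} J.~S.~Ellenberg and D.~Gijswijt, \emph{On large subsets of $\F_q^n$ with no three-term arithmetic progression}, Ann. of Math. \textbf{185} (2017), 339--343.

\bibitem{ehps} C.~Elsholtz, Z.~Hunter, L.~Proske and L.~Sauermann, \emph{Improving Behrend's construction: sets without arithmetic progressions in integers and over finite fields}, preprint, 2024.

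\bibitem{fox} J.~Fox, \emph{A new proof of the graph removal lemma}, Ann. of Math. \textbf{174} (2011), 561--579.

\bibitem{fox-lovasz} J.~Fox and L.~M.~Lov\'asz, \emph{A tight bound for Green's arithmetic triangle removal lemma in vector spaces}, Adv. Math. \textbf{321} (2017), 287--297.

\bibitem{green-reg} B.~Green, \emph{A Szemer\'edi-type regularity lemma in abelian groups, with applications}, Geom. Funct. Anal. \textbf{15} (2005), 340--376.

\bibitem{gt-ia} B.~Green and T.~Tao, \emph{New bounds for Szemer\'edi's theorem, Ia: Progressions of length 4 in finite field geometries revisited}, arXiv preprint, 2012.

\bibitem{gt-iii} B.~Green and T.~Tao, \emph{New bounds for Szemer\'edi's theorem, III: A polylogarithmic bound for $r_4(N)$}, Mathematika \textbf{63} (2017), 944--1040.

\bibitem{green-wolf} B.~Green and J.~Wolf, \emph{A note on Elkin's improvement of Behrend's construction}, in Additive number theory, Springer, 2010, 141--144.

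\bibitem{kelley-meka} Z.~Kelley and R.~Meka, \emph{Strong bounds for 3-progressions}, Proc. 64th IEEE Symposium on Foundations of Computer Science (2023), 933--973.

\bibitem{kss} R.~Kleinberg, W.~Sawin and D.~E.~Speyer, \emph{The growth rate of tri-colored sum-free sets}, Discrete Anal. (2018), Paper No.~12.

\bibitem{ksv} D.~Kr\'al', O.~Serra and L.~Vena, \emph{A removal lemma for systems of linear equations over finite fields}, Israel J. Math. \textbf{187} (2012), 193--207.

\bibitem{kru} S.~Kudekar, T.~Richardson and R.~Urbanke, \emph{Threshold saturation via spatial coupling: why convolutional LDPC ensembles perform so well over the BEC}, IEEE Trans. Inform. Theory \textbf{57} (2011), 803--834.

\bibitem{openai} OpenAI, \emph{Quasipolynomial bounds for arithmetic progressions}, preprint, September 2026, github.com/openai/math.

\bibitem{rankin} R.~A.~Rankin, \emph{Sets of integers containing not more than a given number of terms in arithmetical progression}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{65} (1960/61), 332--344.

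\bibitem{shapira} A.~Shapira, \emph{A proof of Green's conjecture regarding the removal properties of sets of linear equations}, J. London Math. Soc. \textbf{81} (2010), 355--373.

\bibitem{szemeredi} E.~Szemer\'edi, \emph{On sets of integers containing no $k$ elements in arithmetic progression}, Acta Arith. \textbf{27} (1975), 199--245.

\end{thebibliography}

\end{document}
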